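\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}\newcommand{\af}{\mathfrak a}\newcommand{\kf}{\mathfrak k}
\newcommand{\pf}{\mathfrak p}\newcommand{\sk}{\mathfrak s}\newcommand{\nf}{\mathfrak n}
\newcommand{\lf}{\mathfrak l}\newcommand{\uf}{\mathfrak u}\newcommand{\qf}{\mathfrak q}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cI}{\mathcal I}\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}\newcommand{\bG}{\mathbf G}\newcommand{\bB}{\mathbf B}
\newcommand{\bu}{\mathbf u}\newcommand{\eps}{\varepsilon}\newcommand{\ee}{\mathrm e}
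\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}

\title[Uniformly Bounded Principal Series]{Uniformly Bounded Principal Series of Split Semisimple Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the largest open set of parameters for which the principal series of a split real semisimple Lie group can be realized as a uniformly bounded representation on a Hilbert space. It is the tube over an explicit polytope, which is read off from the regular nilpotent elements of the maximal Levi subalgebras.
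\end{abstract}
\maketitle

\section{Introduction}

In~\cite{EM}, Ehrenpreis and Mautner discovered that the spherical principal series of $SL(2,\R)$, namely
\[
\pi_s\begin{pmatrix}a&b\\c&d\end{pmatrix}f(x)=|bx+d|^{-1-s}f\Big(\frac{ax+c}{bx+d}\Big),
\]
is uniformly bounded for a suitable Hilbert norm throughout the strip $|\Re s|<1$, although it is unitarizable there only for real or imaginary $s$. Kunze and Stein~\cite{KS1} treated both principal series on the same strip and deduced their convolution theorem.

For groups of real rank one the picture was completed by Cowling~\cite{Cow}, after contributions such as~\cite{Wil}: uniformly bounded realizations exist on the whole open strip where the spherical functions are bounded. See also~\cite{ACD1}, and~\cite{ACD2} for the optimal bounds on $SL(2,\R)$.

In higher rank, Kunze and Stein continued the principal series of the complex classical groups to certain tubes around the unitary axis~\cite{KS2,KS3,KS4}; see also~\cite{Lip} and the survey~\cite{St}. These constructions combine rank one estimates with intertwining operators and convexity, and they give sufficient conditions. They leave open the problem of finding \emph{how far the continuation goes}. To our knowledge, the literature does not contain the answer for any simple Lie group of higher rank.

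\medskip

In this paper we solve this problem for all split real semisimple groups. Let $\af$ be a split Cartan subalgebra of $\g$. For $\mu\in\af$, write $\g=\bigoplus_j\g_j$ for the eigenspace decomposition of $\ad\mu$, take a regular nilpotent element $e$ of $\g_0$, and set
\[
\kappa(\mu)=\frac12\sum_{j>0}j\dim\ker(\ad e|_{\g_j}).
\]
Let $\cP$ be the polytope of all $\nu$ such that $\nu(\mu)<\kappa(\mu)$ for every Weyl conjugate $\mu$ of a fundamental coweight. We prove that the principal series $I(\sigma,\lambda)$ satisfies
\[
\Re\lambda\in\cP\quad\Longrightarrow\quad I(\sigma,\lambda)\text{ is uniformly bounded}\quad\Longrightarrow\quad\Re\lambda\in\overline{\cP}
\]
(Theorems~\ref{suff} and~\ref{nec}), whether it is irreducible or not. For $Sp(2n,\R)$, in the coordinates in which $\rho=(n,\dots,1)$, the polytope is given by
\[
|s_i|<\tfrac32,\qquad |s_i|+|s_j|<2\quad(i\ne j),\qquad \sum_i|s_i|<\lceil n/2\rceil .
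\]
For $n\ge3$ it reaches beyond the convex hull of the spherical complementary series, on which $|s_i|<1$ (cf.~\cite{Bar}). We do not decide what happens on the boundary of $\cP$, and we do not treat non-split groups, such as the complex ones.

As for the methods, we measure a vector by applying highest weight vectors of the enveloping algebra to its Poisson transform and taking an $L^2$ norm on $NA$. Norms of this shape are familiar for holomorphic functions on Siegel domains (cf., e.g.,~\cite{Cal}). Each highest weight $\gamma$ gives an $NA$-invariant norm. When $\gamma$ is close to a wall of the Weyl chamber, the corresponding reflection is bounded for this norm, so the task is to compare different $\gamma$. This amounts to finitely many wall crossings, as in the variation of invariant theory quotients~\cite{DH}. Each crossing is a Hardy inequality, whose threshold $\kappa(\mu)$ comes from an uncertainty principle; thresholds attached to unstable strata also occur, in an algebraic setting, in~\cite{MN}. For the converse we localize a uniformly bounded representation at a large nilpotent frequency, as is done for other purposes in~\cite{MW,NV}. The group then contracts to a Heisenberg group, which is amenable, so that the limit may be unitarized.

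\medskip

Section~\ref{prel} fixes the notation and contains the facts on $\cP$ and on invariant theory that we need. Section~\ref{norms} introduces the norms and proves the Hardy inequalities. The two theorems are proved in Section~\ref{main}.

\section{Preliminaries}\label{prel}

\subsection{General Notation}

Let $G$ be a connected linear semisimple Lie group whose Lie algebra $\g=\kf\oplus\pf$ is split. Fix an Iwasawa decomposition $G=NAK$ and put $S=NA$, $M=Z_K(\af)$, $B=MS$. We identify $\g$ with its dual by the Killing form $(\cdot,\cdot)$, extended bilinearly, so that roots and weights are elements of $\af$. We write $W$ for the Weyl group, $\cR$ for the root lattice, $\alpha_1,\dots,\alpha_r$ for the simple roots, and $\omega_1,\dots,\omega_r$ for the dual basis. For weights, $\delta>\mu$ means that $\delta-\mu$ is a non-empty sum of positive roots.

Choose an orthonormal basis $(H_i)$ of $\af$ and root vectors with $(X_\alpha,X_{-\alpha})=1$, such that $Y_\alpha=X_\alpha+X_{-\alpha}\in\pf$ and $K_\alpha=X_\alpha-X_{-\alpha}\in\kf$. Let $\cU$ be the enveloping algebra of $\g_\C$, $\cZ$ its centre, and $\cS=\gr\cU$. The Casimir element
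\begin{equation}\label{cas}
\Omega=\sum_iH_i^2+2\sum_{\alpha>0}X_\alpha^2-2\rho-2\sum_{\alpha>0}X_\alpha K_\alpha
\end{equation}
takes the value $(\lambda,\lambda)-(\rho,\rho)$ under the infinitesimal character $\chi_\lambda$. For $\mu\in\cR$, let $E_\mu$ be the irreducible finite-dimensional module with extremal weight $\mu$, with a scalar product for which $\pf$ is Hermitian, and let $e_\mu$ be a unit vector of weight $\mu$. If $\sk=\af\oplus\nf$ acts on a space $V$, then $V^N_\gamma$ denotes its $\nf$-invariant vectors of weight $\gamma$.

For $\sigma\in\widehat M$ and $\lambda\in\af_\C$, the principal series $I(\sigma,\lambda)$ is the space of smooth functions on $G$ with $v(namg)=a^{\lambda+\rho}\sigma(m)v(g)$, on which $G$ acts by right translations $\pi=\pi_\lambda$. Restriction to $K$ identifies it with a Fr\'echet space independent of $\lambda$. We refer to~\cite{Kn} for standard facts on these representations and on the spherical functions $\varphi_\lambda$.

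\begin{definition}
We say that $I(\sigma,\lambda)$ is \emph{uniformly bounded} if it has a continuous Hilbert norm such that $\|\pi(g)v\|\le C\|v\|$ for all $g$ and $v$.
\end{definition}

The completion $H$ is then a uniformly bounded representation with the same $K$-finite vectors. By the Casselman--Wallach theorem~\cite[Chapter 11]{Wal}, the Fr\'echet space of smooth vectors of any Hilbert representation with these $K$-finite vectors is $I(\sigma,\lambda)$. So the definition means infinitesimal equivalence with a uniformly bounded Hilbert representation.

\subsection{The Polytope $\cP$}

For $\mu\in\af$, let $\g_j$ be the $j$-eigenspace of $\ad\mu$, and put $\lf=\g_0$, $\uf=\bigoplus_{j>0}\g_j$, $\bar\uf=\bigoplus_{j<0}\g_j$.

\begin{definition}
Let $d_j$ be the minimum of $\dim\ker(\ad\xi|_{\g_{j,\C}})$ over the nilpotent $\xi\in\lf_\C$. We set
\[
\kappa(\mu)=\frac12\sum_{j>0}jd_j,\qquad\varrho(\mu)=\frac12\sum_{j>0}j\dim\g_j,\qquad
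\cP=\{\nu\in\af\colon(\nu,w\omega_i)<\kappa(\omega_i)\ \ \forall w\in W,\ \forall i\}.
\]
\end{definition}

The minimum is attained at the regular nilpotent elements of $\lf$, and $d_{-j}=d_j$ by duality. Thus $\kappa$ is even and $W$-invariant, and $\cP$ is a $W$-invariant open polytope with $\cP=-\cP$.

\begin{lemma}\label{poly}
The following hold:
\begin{enumerate}
\item if $\nu\in\cP$, then $(\nu,\mu)<\kappa(\mu)$ for every $\mu\neq0$;
\item if $\zeta\in\af$ and $(\zeta,\omega_i)\le0$, then $\sum_{\alpha>0,\,(\alpha,\zeta)\le0}(\alpha,\omega_i)\ge2\kappa(\omega_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume that $\mu=\sum c_i\omega_i$ with $c_i\ge0$. If $e$ is regular nilpotent in $\lf$, then $2\kappa(\mu)=\sum_{c_i>0} c_i\tr(\ad\omega_i|_{\uf^e})$. Each trace is at least $2\kappa(\omega_i)$, as $e$ is a nilpotent element commuting with $\omega_i$. Hence $\kappa(\mu)\ge\sum c_i\kappa(\omega_i)>(\nu,\mu)$.

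(2) Take $\mu=\omega_i$ and write $\zeta=\zeta_0+c\omega_i$ with $\zeta_0\in[\lf,\lf]$ and $c\le0$. By Kostant's convexity theorem~\cite{Ko2}, $\zeta_0$ is conjugate under $\exp(\kf\cap\lf)$ to an element orthogonal to $\af$, that is, to some $\sum_{\alpha>0} c_\alpha Y_\alpha$. So $\zeta_0$ is the $\pf$-component of a nilpotent $\xi\in\lf$. The symmetric part of $\ad\xi$ is positive definite on the span of the $X_\alpha$ with $(\alpha,\zeta_0)>0$, which therefore meets $\ker\ad\xi$ trivially. Thus, for $j>0$, at least $d_j$ roots of $\g_j$ satisfy $(\alpha,\zeta)\le(\alpha,\zeta_0)\le0$.
\end{proof}

\begin{example}
The number $d_j$ counts the irreducible summands of $\g_j$ under a principal $\mathfrak{sl}_2$ of $\lf$. For the classical algebras and $\mu=(1,\dots,1,0,\dots,0)$ with $k$ ones, the Clebsch--Gordan rule gives the second column below. The third column describes $\cP$ in the usual coordinates; the remaining inequalities follow from those displayed.
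\[
\begin{array}{l|l|l}
\mathfrak{sl}(n,\R)&\frac12\min(k,n-k)&|s_i|<\frac12\quad(\sum s_i=0)\\[2pt]
\mathfrak{so}(n+1,n)&\frac12\min(k,2n-2k+1)+\lfloor k/2\rfloor&|s_i|<\frac12\\[2pt]
\mathfrak{sp}(2n,\R)&\frac12\min(k,2n-2k)+\lceil k/2\rceil&|s_i|<\frac32,\ |s_i|+|s_j|<2,\ \sum|s_i|<\lceil n/2\rceil\\[2pt]
\mathfrak{so}(n,n)&\frac12\min(k+1,2n-2k)+\lfloor k/2\rfloor&|s_i|<1,\ \sum|s_i|<\lfloor n/2\rfloor
\end{array}
\]
For $G_2$ one finds the hexagon $|\nu(\alpha^\vee)|<3/2$, with $\alpha$ running through the long roots.
\end{example}

\subsection{Highest Weight Vectors in the Enveloping Algebra}

From here to the end of Section~\ref{norms} we assume that $r\ge2$. Put $\cA_\gamma=\cU^N_\gamma$, for the adjoint action. By symmetrization, $\gr\cA_\gamma=\cS^N_\gamma$. The algebra $\cS^N$ is generated by finitely many homogeneous weight vectors $p_i$, and each $\cA_\gamma$ is a finitely generated $\cZ$-module. For a set $I$ of indices, let $C_I$ be the closed convex cone spanned by the weights of the $p_i$, $i\in I$.

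\begin{definition}
Fix a finite arrangement of rational linear hyperplanes in $\af$, containing the root hyperplanes, such that every $C_I$ is a union of its faces. A \emph{chamber} is an open face contained in the dominant cone, and its \emph{walls} are the faces of codimension one in its closure. A wall contained in $\beta^\perp$, for a simple root $\beta$, is a \emph{boundary} wall. The other walls consist of regular elements and are called \emph{interior}.

A non-zero dominant $\gamma\in\cR$ is \emph{good} if $\cS^N_{q\gamma}=(\cS^N_\gamma)^q$ for all $q\ge1$.
\end{definition}

By finite generation, every non-zero dominant $\gamma\in\cR$ has a good multiple. Multiples of a good $\gamma$ are good, and $\cA_{q\gamma}=(\cA_\gamma)^q$ by induction on the degree.

\begin{lemma}\label{div}
Let $\gamma'\in\cR$ lie in a chamber, let $\gamma$ be a good weight in the closure of that chamber, and let $\delta\in\cR$. Then $\cA_{m\gamma'+\delta}\subseteq\cA_\gamma\cU$ for all large $m$.
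\end{lemma}

\begin{proof}
Choose $n_0$ such that, whenever $\gamma\in C_I$, the monomial $\prod_{i\in I}p_i^{n_0}$ is divisible by a monomial whose weight is a positive integer multiple of $\gamma$. Given a monomial of weight $m\gamma'+\delta$, let $I$ index the exponents which are at least $n_0$. Then $m\gamma'$ is at bounded distance from $C_I$. For large $m$ this forces $\gamma'\in C_I$, whence $\gamma\in C_I$. Since $\gamma$ is good, $\cS^N_{m\gamma'+\delta}=\cS^N_\gamma\cS^N_{m\gamma'+\delta-\gamma}$. This identity lifts to $\cU$ by induction on the degree.
\end{proof}

We now fix, until the end of Section~\ref{norms}, a chamber, one of its walls, a good weight $\gamma$ in the wall, and $\mu\in\cR$ orthogonal to the wall and pointing into the chamber. For a boundary wall we take $\mu=\beta$. Note that
\begin{equation}\label{pos}
(\gamma,\delta)>0=(\gamma,\mu)\qquad\text{for every weight $\delta>\mu$ of $E_\mu$.}
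\end{equation}
Indeed, either $\gamma$ is regular, or $\beta$ is the only positive root orthogonal to $\gamma$ and no $m\beta$ with $m\ge2$ is a weight of $E_\beta$.

\begin{proposition}\label{git}
Let $\gamma'\in\cR$ lie in the chamber, let $\cI=\cA_{q_0\gamma}\cU$ with $q_0\geq1$, and let $\cJ\subseteq\cI$ be an $\ad\sk$-stable right ideal. Assume that $\cJ$ contains $\cA_{q_0\gamma}\cA_{m\gamma'}$ for all large $m$, but contains no $\cA_{q\gamma}$ with $q\ge q_0$. Put $\cL=\cI/\cJ$.

Then there is $\delta_0\in\cR$ with $(\delta_0,\mu)\ge0$ such that, for infinitely many $q$, the space $(\cL\otimes E_\mu)^N_{q\gamma+\delta_0+\mu}$ is non-zero, and each of its non-zero elements is the sum of a term $u\otimes e_\mu$, $0\ne u\in\cL^N_{q\gamma+\delta_0}$, and of terms whose weights in $E_\mu$ are $>\mu$.
\end{proposition}

\begin{proof}
\textsc{Step I.} Let $\bG$ be the simply connected complex group of $\g_\C$ and $\bB$ the Borel subgroup of $\sk_\C$. Filter $\cL$ by means of the degree in $\cU$ and of a finite set of generators of $\cA_{q_0\gamma}$. Then $\gr\cL$ is a $\bB$-equivariant quotient of a finite sum of copies of $\C_{q_0\gamma}\otimes\cS$, and is killed by $\cS^N_{m\gamma'}$ for large $m$. It defines a $\bG$-equivariant coherent sheaf $\cF$ on $\bG\times_\bB\g_\C\cong\bG/\bB\times\g_\C$, and
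\[
H^i(\bB,\gr\cL\otimes\C_{-\eps})=H^i(\cF(\eps))^\bG.
\]
Here $\cF(\eps)$ is the twist by the line bundle of $\C_{-\eps}$, which is globally generated for dominant $\eps$. When this group vanishes, so does $H^i(\bB,\cL\otimes\C_{-\eps})$. We claim that
\begin{equation}\label{h1}
H^1(\bB,\cL\otimes\C_{-q\gamma-\delta})=0\qquad\text{if $\delta\in\cR$, $(\delta,\mu)\ge0$, and $q\ge q(\delta)$.}
\end{equation}
For an interior wall, the bundle of $\gamma$ is ample and this is Serre's vanishing theorem. For a boundary wall, it is the pull-back of an ample bundle under the $\mathbb P^1$-fibration $p\colon\bG/\bB\to\bG/\mathbf P_\beta$. The sheaf $\cF(\delta)$ is a quotient of a sum of line bundles of non-negative degree on the fibres, so $R^1p_*\cF(\delta)=0$. Serre's theorem applied to $p_*\cF(\delta)$ then gives~\eqref{h1}.

\textsc{Step II.} Let $\Delta$ be the set of $\delta\in\cR$ such that $(\delta,\mu)\ge0$ and $\cL^N_{q\gamma+\delta}\ne0$ for infinitely many $q$. It contains $0$. Let us show that $(\cdot,\mu)$ is bounded on $\Delta$.

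Since the fundamental line bundles are globally generated, the sum of the $H^0(\cF(\eps))$ over all dominant $\eps$ is finitely generated over the algebra generated by $\cS$ and by their sections. Taking $\bG$-invariants, we see that the sum of the $(\gr\cL)^N_\eps$, $\eps$ dominant, is a finitely generated $\cS^N$-module. It is killed by a power of $\prod_{i\in I}p_i$ whenever $\gamma'\in C_I$. Hence its weights lie in finitely many translates of cones $C_I$ with $\gamma'\notin C_I$. If one of these translates contains $q\gamma+\delta$ for infinitely many $q$, then $\gamma\in C_I$. In that case $(\cdot,\mu)\le0$ on $C_I$, for otherwise $C_I$ would meet the chamber and thus contain $\gamma'$. This proves the bound.

\textsc{Step III.} Let $\delta_0\in\Delta$ maximize $(\cdot,\mu)$, put $\gamma_q=q\gamma+\delta_0+\mu$, and take $q$ large with $\cL^N_{q\gamma+\delta_0}\neq0$. Every weight $\delta\ne\mu$ of $E_\mu$ satisfies $(\mu-\delta,\mu)>0$. By maximality and by~\eqref{h1},
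\[
H^i(\bB,\cL\otimes\C_{\delta-\gamma_q})=0\qquad(i=0,1;\ \delta\ne\mu).
\]
The case $i=1$ shows that every $u\otimes e_\mu$, with $u\in\cL^N_{q\gamma+\delta_0}$, lifts to an element of $(\cL\otimes U(\nf)e_\mu)^N_{\gamma_q}$. Now take any non-zero element of $(\cL\otimes E_\mu)^N_{\gamma_q}$, and a minimal weight $\delta$ of $E_\mu$ occurring in it. The corresponding coefficients lie in $\cL^N_{\gamma_q-\delta}$, so $\delta=\mu$ by the case $i=0$.
\end{proof}

\section{Invariant Norms on Eigenfunctions}\label{norms}

\subsection{The Seminorms $\|\cdot\|_{\eta}$}

Fix $\sigma$, a compact set $\Sigma\subseteq\cP+i\af$, and a non-zero $K$-isotypic component $(\tau,V_0)$ of the principal series, with projector $P_0$. All constants in this section are uniform for $\lambda\in\Sigma$. The algebra $\cU$ acts on functions on $G$ by left-invariant operators, and $ds$ is a left Haar measure on $S$.

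\begin{definition}
Let $\cE_\lambda$ be the space of smooth $f\colon G\to V_0$ such that $f(gk)=\tau(k)^{-1}f(g)$ and $zf=\chi_{-\lambda}(z)f$ for $z\in\cZ$. For $v\in I(\sigma,\lambda)$, define $f_v\in\cE_\lambda$ by $f_v(g)=P_0\pi(g)^{-1}v$. For a good weight $\eta$, fix generators $u_i$ of the $\cZ$-module $\cA_\eta$, and set
\[
\|f\|_{\eta}^2=\sum_i\int_S|u_if|^2\,ds,\qquad\|f\|_{\eta,\theta}^2=\sum_i\int_S|u_if|^2\,\theta\,ds,
\]
where $\theta$ is the following weight attached to the wall.
\end{definition}

For an interior wall, $\theta=1$. For a boundary wall, let $G_\beta$ be the subgroup generated by $\exp\R X_{\pm\beta}$, and $K_\beta=K\cap G_\beta$. Then $S=S^\beta\rtimes(S\cap G_\beta)$, where the Lie algebra of $S^\beta$ is spanned by $\beta^\perp\subseteq\af$ and by the $X_\alpha$ with $0<\alpha\ne\beta$. Identify $S\cap G_\beta\cong G_\beta/K_\beta$ with the upper half-plane, let $z(s)$ be the image of $s\in S$, and put
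\[
x=\Re z/\Im z,\qquad\theta=(1+x^2)^{-1}.
\]
Then $x(sa)=a^{-\beta}x(s)$ and $x(s\exp tX_\beta)=x(s)+ct$ with $c\ne0$, while $X_\alpha x=0$ for the other $\alpha>0$.

\begin{lemma}\label{ell}
If $D\in\cA_\eta\cU$, then $\|Df\|_{L^2(S,\theta)}\le C_D\|f\|_{\eta,\theta}$ for all $f\in\cE_\lambda$. The same holds without $\theta$.
\end{lemma}

\begin{proof}
Let $F_i\in\cE_\lambda$ be obtained by applying to $f$ the right-invariant operator which agrees with $u_i$ at the identity. Then $u_iD'f(na)=a^\eta D'F_i(na)$ for every $D'\in\cU$. By~\eqref{cas}, $F_i$ satisfies a left-invariant elliptic system on $S$. Hence $|D'F_i(s)|^2$ is bounded by a multiple of the integral of $|F_i|^2$ on the unit ball about $s$. On that ball $a^\eta$ and $\theta$ vary by bounded factors, and it suffices to integrate in $s$.
\end{proof}

\begin{proposition}\label{finite}
If $q_0$ is large enough, then $v\mapsto\|f_v\|_{q_0\gamma,\theta}$ is bounded by a continuous seminorm on $I(\sigma,\lambda)$, independent of $\lambda\in\Sigma$.
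\end{proposition}

\begin{proof}
\textsc{Step I.} Write $g=k'\ee^{-X}k$ with $k,k'\in K$ and $X$ dominant. Let $h(X)$ be the maximum of $|(\Re\lambda,wX)|$ for $\lambda\in\Sigma$ and $w\in W$. It is sublinear, and $h(\omega_i)<\kappa(\omega_i)$. Let $r_i(k)$ be the norm of the part of $ke_\gamma$ whose weights $\delta$ satisfy $(\delta,\omega_i)\le0$. We claim that, given $m$, for $q_0$ large and $u\in\cA_{q_0\gamma}$,
\begin{equation}\label{maj}
|uf_v(g)|\le p(v)\,F(g),\qquad F(g)=\ee^{h(X)}\varphi_0(\ee^X)\prod_i\big(r_i(k)+\ee^{-(\alpha_i,X)}\big)^m,
\end{equation}
where $p$ is a continuous seminorm.

If $\tilde\pi$ is the contragredient of $\pi$, the components of $uf_v(g)$ have the form
\[
\langle\pi(k')^{-1}v,\ \tilde\pi(\ee^{-X})\tilde\pi(\Ad(k)u)\tilde\pi(k)\tilde v\rangle .
\]
Matrix coefficients of smooth vectors at $\ee^{-X}$ are $O(\ee^{h(X)}\varphi_0(\ee^X))$. Fix $i$ and grade $\cU$ by $\ad\omega_i$. We may assume that $u$ is a product of $q_0$ elements of $\cA_\gamma$. Each factor of $\Ad(k)u$ is the image of $ke_\gamma$ under an equivariant map $E_\gamma\to\cU$. It is therefore the sum of a part in grades $\ge1$ and of a part of size $O(r_i(k))$ in grades $\ge-C_\gamma$. Expand the product. If $q_0$ is large, then each term either is $O(r_i(k)^{mr})$, or lies in grades $\ge mr$. In the latter case, order the monomials so that the root vectors of positive grade come first, and move these across $\ee^{-X}$ and onto $v$. This gains a factor $\ee^{-mr(\alpha_i,X)}$. The geometric mean of the $r$ resulting bounds is~\eqref{maj}.

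\textsc{Step II.} Put $e=e_{2\rho}$ and $\Theta(g)=\min_{k''\in K_\beta}\|gk''e\|^{-1}$, where $K_\beta$ is read as $\{1\}$ for an interior wall. The invariant measure of $K\backslash G\cong S$ is $dg=\|se\|\,ds$. We have
\[
\int_SF^2\theta\,ds\le2\int_{K\backslash G}F^2\Theta\,dg.
\]
This is clear for an interior wall. For a boundary wall, $F$ is bi-invariant under $K_\beta$, so integration of $F^2$ over $S^\beta$ gives a function of the hyperbolic distance $d$ from $z$ to $i$. It remains to integrate this function against $\theta$ on the left, and against $\ee^{-d}\Im z$ on the right. On the circle of radius $d$ these weights have means $1/\cosh d$ and $\ee^{-d}$, respectively.

\textsc{Step III.} For $I\subseteq\{1,\dots,r\}$, let $W_I$ consist of the $w\in W$ with $(w\gamma,\omega_i)\le0$ for all $i\in I$ and, for a boundary wall, with $w\beta<0$. Put
\[
\psi_I(k)=\max\{|\langle kk''e,e_{2w\rho}\rangle|\colon k''\in K_\beta,\ w\in W_I\}.
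\]
For every $k$ there are $k''$ and $w$ with $kk''\in NwB$, and with $w\beta<0$ in the boundary case. All weights of $ke_\gamma$ are then $\ge w\gamma$. So if $r_i(k)\ne0$ for all $i\in I$, then $w\in W_I$ and $\psi_I(k)\neq0$. By \L ojasiewicz's inequality for continuous semialgebraic functions, $\prod_{i\in I}r_i^m\le C\psi_I$ for large $m$. Now $\Theta(g)$ is at most $\|\ee^{-X}ke\|^{-1}$, and also at most $\psi_I(k)^{-1}\max_{w\in W_I}\ee^{2(w\rho,X)}$. Therefore
\[
\prod_{i\in I}r_i(k)^{2m}\,\Theta(g)\le C\,\|\ee^{-X}ke\|^{-1/2}\max_{w\in W_I}\ee^{(w\rho,X)}.
\]
Recall that $\int_K\|\ee^{-X}ke\|^{-1/2}dk=\varphi_0(\ee^X)\le C(1+|X|)^C\ee^{-(\rho,X)}$, and that $dg\le C\ee^{2(\rho,X)}dk\,dX$. Expanding the product in~\eqref{maj}, we bound $\int F^2\Theta\,dg$ by a sum, over $I$ and $w\in W_I$, of integrals over the dominant cone of
\[
C(1+|X|)^C\exp\Big(2h(X)-(\rho-w\rho,X)-2m\sum_{i\notin I}(\alpha_i,X)\Big).
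\]
The exponent is sublinear, so it suffices that it be negative at each $\omega_i$. For $i\notin I$ this holds when $m$ is large. For $i\in I$ it follows from Lemma~\ref{poly}(2) with $\zeta=w\gamma$, because $\rho-w\rho$ is the sum of the roots $\alpha>0$ with $(\alpha,w\gamma)\le0$.
\end{proof}

\subsection{Semiclassical Limits}

The Hardy inequalities will be proved by contradiction, and we first describe the limit objects. Limits of bounded sequences are taken along free ultrafilters.

Let $\cD$ be the space of sequences of smooth functions $S\to V_0$, each of whose left-invariant derivatives is bounded in $L^2(S,\theta)$, modulo the sequences which tend to $0$ in $L^2(S,\theta)$. Integration by parts shows that $\sk$ acts on $\cD$. For $q\ge1$ we endow $\cD$ with the limit of the scalar products of $L^2(S,\theta_q)$, and we define a function $b$, as follows:
\[
\theta_q=1,\quad b=0\quad\text{(interior wall)};\qquad
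\theta_q=\frac1{1+y^2},\quad b=\frac{y^2}{1+y^2},\quad y=q^{3/4}x\quad\text{(boundary wall)}.
\]
Terms and conditions involving $\beta$ are to be ignored for an interior wall. By the transformation rules of $x$ and $ds$, the Hermitian parts of $H\in\af$ and of the root vectors are
\begin{equation}\label{herm}
\Re H=(\rho,H)-(\beta,H)\,b,\qquad\Re X_\alpha=0\quad(0<\alpha\ne\beta),\qquad\|\Re X_\beta\|\le Cq^{3/4}.
\end{equation}
For a boundary wall and for every $\eps>0$ we also have
\begin{equation}\label{poin}
\langle b\phi,\phi\rangle\ge(\tfrac12-\eps)\|\phi\|^2-C_\eps q^{-3/2}\|X_\beta\phi\|^2\qquad(\phi\in\cD).
\end{equation}
To see this, work on each line $s\exp\R X_\beta$, with the measure $dy/(1+y^2)$. The mean of $b$ on $[-T,T]$ tends to $1/2$ as $T\to\infty$, the oscillation of $\phi$ on $[-T,T]$ is at most $C_T\|\partial_y\phi\|$, and $b\ge1/2$ for $|y|\ge1$.

\begin{definition}
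Take $f_\ell\in\cE_{\lambda_\ell}$, with $\lambda_\ell\to\lambda$ in $\Sigma$ and with $\|f_\ell\|_{q_0\gamma,\theta}$ bounded. The associated \emph{limit map} is
\[
\Lambda\colon\cI=\cA_{q_0\gamma}\cU\to\cD,\qquad\Lambda(D)=(Df_\ell|_S)_\ell .
\]
We put $\cJ=\{D\in\cI\colon\Lambda(D\cU)=0\}$ and $\cL=\cI/\cJ$.
\end{definition}

The map $\Lambda$ is well defined by Lemma~\ref{ell}. For $X\in\sk$, $Y\in\kf$, and $z\in\cZ$,
\[
\Lambda(XD)=X\Lambda(D),\qquad\Lambda(DY)=-\tau(Y)\Lambda(D),\qquad\Lambda(Dz)=\chi_{-\lambda}(z)\Lambda(D).
\]
In particular, $\cJ$ is a right ideal stable under $\ad\sk$. For a finite-dimensional $\g$-module $E$, we make $\cL\otimes E$ a right $\cU$-module by $(u\otimes e)*Z=uZ\otimes e-u\otimes Ze$. If $\bu\in(\cL\otimes E)^N_{\gamma_q}$, then $\bu*X=X\bu-(\gamma_q,X)\bu$ for $X\in\sk$, where $X\bu$ is left multiplication in $\cL$. Setting $\Phi=(\Lambda\otimes1)\bu$ and $\widehat X=X-(\gamma_q,X)$, we get
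\begin{equation}\label{transfer}
(\Lambda\otimes1)(\bu*X_1\cdots X_mD)=T_D\widehat X_1\cdots\widehat X_m\Phi\qquad(X_i\in\sk,\ D\in U(\kf)),
\end{equation}
where $T_D$ is a fixed endomorphism of $V_0\otimes E$ and $T_1=1$. As $\cU=U(\sk)U(\kf)$, the case $E=\C$ shows that $\Lambda$ is injective on each weight space of $\cL^N$.

Suppose now that, for infinitely many $q$, we are given a limit map, a weight $\gamma_q=q\gamma+O(1)$, and $\bu\in(\cL\otimes E)^N_{\gamma_q}$ with $\|\Phi\|=1$. Here $E$ is fixed, while the limit map may depend on $q$. Put $\widehat\Delta=\sum\widehat H_i^2+2\sum_{\alpha>0}X_\alpha^2$. Let $\|\phi\|_m$ be the sum of the norms of $q^{-l}\widehat X_1\cdots\widehat X_l\phi$, for $l\le m$ and for the $X_i$ in a basis of $\sk$. Call a family $(\phi_q)$ in $\cD$ \emph{tame} if $\|\phi_q\|_m$ is bounded and $\|q^{-2}\widehat\Delta\phi_q\|_m\to0$ for every $m$. Let $\cK$ be the Hausdorff completion of the space of tame families for the limit scalar product.

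\begin{lemma}\label{semi}
The following hold:
\begin{enumerate}
\item every component $\phi$ of $\Phi$ satisfies $\|q^{-2}\widehat\Delta\phi\|_m\le C_m/q$ and $\|\phi\|_m\le C_m(\|\phi\|+1/q)$;
\item the $q^{-1}\widehat X$, $X\in\sk$, induce commuting bounded normal operators on $\cK$, whose joint spectrum consists of forms $X\mapsto(\xi,X)$ with $\xi\in-\gamma+i\pf$;
\item let $u\in\cL^N$ have weight $q\gamma+O(1)$, with $\phi=\Lambda(u)$ bounded. If $D\in\cU$ has degree $m$ and symbol $p$, then $q^{-m}\Lambda(uD)=p(\xi)\phi$ in $\cK$. In particular, the spectral measure of $\phi$ is carried by nilpotent elements $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{herm}, $\Re(q^{-1}\widehat X)=-(\gamma,X)+O(q^{-1/4})$. Integrating by parts in $\langle\widehat\Delta\phi,\phi\rangle$, we obtain the case $m=0$ of
\[
\|\phi\|_{m+1}\le C_m\big(\|\phi\|_m+\|q^{-2}\widehat\Delta\phi\|_m\big).
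\]
The general case follows for large $q$ by applying this to the derivatives of $\phi$, since the commutators contribute $O(q^{-1})\|\phi\|_{m+1}$. A component of $\Phi$ is $\Lambda(u')$ for a coefficient $u'$ of $\bu$, and $\Lambda(u'\Omega)=\chi_{-\lambda}(\Omega)\Lambda(u')$. Right multiplication by $\Omega$ differs from $*\Omega$ by terms of order $\le1$. So~\eqref{cas} and~\eqref{transfer} give $\|q^{-2}\widehat\Delta\Phi\|_m\le C_mq^{-1}\|\Phi\|_{m+1}$. By induction all $\|\Phi\|_m$ are bounded, and (1) follows.

The operators $q^{-1}\widehat X$ preserve tameness and are bounded on $\cK$ by the case $m=0$. Their commutators are $O(q^{-1})$ and their Hermitian parts tend to $-(\gamma,X)$. Since the Killing form puts $\pf$ and $\sk$ in duality, (2) follows.

For (3), apply (1) and~\eqref{transfer} with $E=\C$; a bounded change of $\gamma_q$ does not affect $\cK$. Only the monomials of $D$ of degree $m$ in $\sk$ survive in the limit, and $\xi$ is orthogonal to $\kf$. Taking $D\in\cZ$ shows that the invariant polynomials without constant term vanish almost everywhere.
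\end{proof}

\begin{lemma}\label{stab}
If $q_0$ is large enough, then every limit map with $\cA_{q\gamma}\subseteq\cJ$ for some $q\ge q_0$ is zero.
\end{lemma}

\begin{proof}
Otherwise, for infinitely many $q$, there are a limit map and $u\in\cA_{q\gamma}$ such that $\|\Lambda(u)\|=1$ and $\Lambda(u\cA_\gamma)=0$. By Lemma~\ref{semi}, there is a nilpotent $\xi\in-\gamma+i\pf$ at which $\cS^N_\gamma$ vanishes. Since $\gamma$ is good, so does $\cS^N_{l\gamma}$ for every $l\ge1$.

If $R$ is an invariant polynomial on $\g_\C\times E_\gamma$, homogeneous of degree $l$ in the second variable, then $R(\cdot,e_\gamma)\in\cS^N_{l\gamma}$. Hence $(\xi,e_\gamma)$ lies in the null cone. By the Hilbert--Mumford criterion there is $Z\in i\kf\oplus\pf$ such that $\xi$ and $e_\gamma$ are sums of eigenvectors of $Z$ with positive eigenvalues. Then $(\xi,Z)=0$, and taking real parts gives $(\gamma,Z)=0$. But $(\gamma,Z)=\langle Ze_\gamma,e_\gamma\rangle>0$.
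\end{proof}

\subsection{Hardy Inequalities Across a Wall}

\begin{proposition}\label{hardy}
Let $q_0$ be as in Lemma~\ref{stab}, and let $\gamma'$ be any good weight in the chamber. There is $C$ such that
\[
\|f\|_{q_0\gamma,\theta}\le C\|f\|_{\gamma'}
\]
for every $\lambda\in\Sigma$ and every $f\in\cE_\lambda$ for which the left-hand side is finite.
\end{proposition}

\begin{proof}
\textsc{Step I.} Assume that $\|f_\ell\|_{q_0\gamma,\theta}=1$ and $\|f_\ell\|_{\gamma'}\to0$, and consider the associated limit map, which is not zero. By Lemmas~\ref{div} and~\ref{ell}, $\cJ$ contains $\cA_{q_0\gamma}\cA_{m\gamma'}$ for large $m$. By Lemma~\ref{stab}, it contains no $\cA_{q\gamma}$. So Proposition~\ref{git} applies; put $E=E_\mu$ and $\gamma_q=q\gamma+\delta_0+\mu$.

The operator $*\Omega$ preserves $(\cL\otimes E)^N_{\gamma_q}$. Since $\cL$ has an infinitesimal character, a theorem of Kostant~\cite{Ko3} shows that $*\Omega$ is annihilated by a polynomial whose roots have the form $(\lambda+\nu,\lambda+\nu)-(\rho,\rho)$, with $\nu$ or $-\nu$ a weight of $E$. For infinitely many $q$ we may thus choose an eigenvector $\bu$, with the same $\nu$, and with $\|\Phi\|=1$. By Lemma~\ref{poly}(1),
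\begin{equation}\label{small}
\Re(\lambda,\nu)<\kappa(\mu),\qquad|\nu|\le|\mu|.
\end{equation}
Write $\bu=\sum u_i\otimes e_i$ and $\Phi=\phi\otimes e_\mu+\Phi'$, where $\Phi'=\sum_{\delta>\mu}\Phi_\delta$ is decomposed along the weights of $E$.

Let $(Z_a)$ and $(Z^a)$ be dual bases of $\g$. Since $\Omega$ acts on $E$ by $|\mu|^2+2\varrho(\mu)$, expanding $\bu*\Omega$ gives
\[
\sum_{a,i}u_iZ_a\otimes Z^ae_i=c\,\bu,\qquad c=\varrho(\mu)-(\lambda,\nu)+\tfrac12(|\mu|^2-|\nu|^2).
\]
Now $\sum Z_a\otimes Z^a=\sum H_i\otimes H_i+\sum_{\alpha>0}(X_\alpha\otimes Y_\alpha-K_\alpha\otimes X_\alpha)$. By~\eqref{transfer} we obtain
\begin{equation}\label{system}
\Xi\Phi+T\Phi=c\,\Phi,\qquad\Xi=\sum_i\widehat H_i\otimes H_i+\sum_{\alpha>0}X_\alpha\otimes Y_\alpha,
\end{equation}
where $T=1\otimes\big(\sum H_i^2+\sum_{\alpha>0}Y_\alpha X_\alpha\big)+\sum_{\alpha>0}\tau(K_\alpha)\otimes X_\alpha$ is a fixed endomorphism of $V_0\otimes E$. As $\|X_\alpha e_\mu\|^2=\max(0,-(\alpha,\mu))$, the diagonal entry of $T$ at $e_\mu$ is $|\mu|^2+\varrho(\mu)-(\rho,\mu)$.

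\textsc{Step II.} Take the real part of the scalar product of~\eqref{system} with $\Phi$. By~\eqref{herm},
\[
\sum_\delta\big[(\rho-\gamma_q,\delta)\|\Phi_\delta\|^2-(\beta,\delta)\langle b\Phi_\delta,\Phi_\delta\rangle\big]+\Re\langle T\Phi,\Phi\rangle=\Re c+O(q^{3/4})\|\Phi'\|^2 .
\]
The error comes from $\Re X_\beta\otimes Y_\beta$; it involves only $\Phi'$ because $\Phi_{\mu\pm\beta}=0$. By~\eqref{pos}, it follows that $\|\Phi'\|=O(q^{-1/2})$ and $\|\phi\|\to1$. Put $\mathsf E=\lim q\sum_\delta(\gamma,\delta)\|\Phi_\delta\|^2$. Passing to the limit and using~\eqref{small}, we find
\begin{equation}\label{energy}
\mathsf E+(\beta,\mu)\lim\langle b\phi,\phi\rangle=\Re(\lambda,\nu)-\tfrac12(|\mu|^2-|\nu|^2)-(\delta_0,\mu)<\kappa(\mu).
\end{equation}
We shall prove the opposite inequality.

\textsc{Step III.} By Lemma~\ref{semi}(1), $\phi$ and the components of $q^{1/2}\Phi'$ are tame. Let $\mathsf m$ be the spectral measure of $\phi$, a probability measure carried by nilpotent elements. Dividing~\eqref{system} by $q$ gives $\xi e_\mu=0$ for $\mathsf m$-almost every $\xi$. Since $\xi\in\pf_\C$, this implies $\xi\in\lf_\C$.

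Fix $j>0$, and let $\alpha,\alpha'$ run through the roots of $\g_{-j}$. Write $|\alpha|$ for the positive root among $\pm\alpha$. Put $x_\alpha=q^{-1/2}X_{|\alpha|}\phi$, and let $\sum z_\alpha\otimes X_\alpha e_\mu$ be the orthogonal projection of $q^{1/2}\Phi'$ on $\cD\otimes\g_{-j}e_\mu$. Then $z_\alpha=0$ for $\alpha<0$. Multiply~\eqref{system} by $q^{-1/2}$ and project it on the same subspace:
\begin{equation}\label{xz}
\sum_\alpha x_\alpha\otimes X_\alpha e_\mu+\mathrm{proj}\big(q^{-1}\Xi\cdot q^{1/2}\Phi'\big)=q^{-1/2}\,\mathrm{proj}\,(c-T)\Phi .
\end{equation}
In particular the $x_\alpha$ are tame. For a boundary wall, the case $\alpha=-\beta$ gives $\|X_\beta\phi\|=O(q^{1/2})$, so that, by~\eqref{poin},
\begin{equation}\label{half}
\lim\langle b\phi,\phi\rangle\ge\tfrac12 .
\end{equation}

Let $\mathsf G_{\alpha\alpha'}(\xi)$ and $\mathsf C_{\alpha\alpha'}(\xi)$ be the densities, with respect to $\mathsf m$, of the absolutely continuous parts of the spectral measures of the pairs $(z_\alpha,z_{\alpha'})$ and $(x_\alpha,x_{\alpha'})$. They are positive semi-definite matrices. In the basis $(X_\alpha)$ of $\g_{-j}$, let $\mathsf A$ and $\Gamma$ be the matrices of $\ad\xi$ and $\ad\gamma$, and let $\Pi$ be the projection on the positive roots. Then, almost everywhere,
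\[
\mathsf A^{T}=\mathsf A,\qquad\mathsf A+\mathsf A^*=-2\Gamma,\qquad\mathsf G=\Pi\mathsf G\Pi,\qquad\mathsf C=\mathsf A\mathsf G\mathsf A^* .
\]
The last identity follows from~\eqref{xz}, because $\xi\in\lf_\C$ kills $e_\mu$ and commutes with the projection.

We now use the commutation relations. Let $\alpha,\alpha'\ne-\beta$, so that $X=X_{|\alpha|}$ and $X'=X_{|\alpha'|}$ are skew-Hermitian, and let $R$ be a polynomial in the operators $q^{-1}\widehat X_i$. Then
\[
\langle Rx_\alpha,x_{\alpha'}\rangle-\langle Rx_{\alpha'},x_\alpha\rangle=\langle R\,q^{-1}[X,X']\phi,\phi\rangle+q^{-1/2}\langle[X,R]x_{\alpha'}-[X',R]x_\alpha,\phi\rangle,
\]
and the last term tends to $0$. Hence $\mathsf C_{\alpha\alpha'}-\mathsf C_{\alpha'\alpha}=(\xi,[X,X'])$. For $\alpha>0$, this equals $0$ if $\alpha'>0$, and $\mathsf A_{\alpha\alpha'}$ if $\alpha'<0$.

Let $a\in\ker\mathsf A$ satisfy $a_{-\beta}=0$. Then $\mathsf C^Ta=0$ and $\mathsf Ca=-2\mathsf A\mathsf G\Gamma a$. By the preceding relations,
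\[
-2\Pi\mathsf A\mathsf G\Gamma a=\Pi(\mathsf C-\mathsf C^T)a=\Pi\mathsf A(1-\Pi)a=-\Pi\mathsf A\Pi a .
\]
Since $\Gamma$ is positive definite on the range of $\Pi$, the matrix $\Pi\mathsf A$ is injective there. Therefore
\[
\mathsf G\Gamma\,\Pi a=\tfrac12\,\Pi a .
\]
Likewise $\Gamma$ is negative on the negative roots other than $-\beta$, so $\Pi a=0$ only if $a=0$. All eigenvalues of $\mathsf G\Gamma$ are non-negative, because $\mathsf G=\Pi\mathsf G\Pi\ge0$. We conclude that $\tr(\mathsf G\Gamma)\ge d_j/2$, except that $d_j$ is replaced by $d_j-1$ for a boundary wall and $j=(\beta,\mu)$. As $\|X_\alpha e_\mu\|^2=j$, summing over $j$ gives
\[
\mathsf E\ge\sum_{j>0}j\int\tr(\mathsf G\Gamma)\,d\mathsf m\ge\kappa(\mu)-\tfrac12(\beta,\mu),
\]
where the last term is absent for an interior wall. Together with~\eqref{half}, this contradicts~\eqref{energy}.
\end{proof}

\section{Uniformly Bounded Principal Series}\label{main}

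\subsection{Parameters Inside the Tube}

\begin{theorem}\label{suff}
If $\Re\lambda\in\cP$, then $I(\sigma,\lambda)$ is uniformly bounded for every $\sigma$.
\end{theorem}

For $r=1$ this is the result of Kunze and Stein~\cite{KS1}, so we assume that $r\ge2$.

\begin{proof}
\textsc{Step I.} Fix a compact $\Sigma\subseteq\cP+i\af$. In each wall choose a good weight $\gamma$, and choose $q_0$ so large that Propositions~\ref{finite} and~\ref{hardy} hold for all the walls. By Lemma~\ref{div}, each chamber contains a good weight $\gamma'$ such that $\cA_{\gamma'}\subseteq\cA_{q_0\gamma}\cU$ for all its walls. Let $f=f_v$, with $v\in I(\sigma,\lambda)$ and $\lambda\in\Sigma$.

For an interior wall, Lemma~\ref{ell} and the two propositions show that $\|f\|_{q_0\gamma}$ is equivalent to $\|f\|_{\gamma'}$ for both adjacent chambers. Any two chambers are joined through interior walls, so all the $\|f\|_{\gamma'}$ are equivalent. Adding a hyperplane to the arrangement if necessary, we may assume that an interior wall exists. Let $\mathsf N_\lambda(v)=\|f_v\|_{\gamma'}$ for one chamber. It is a Hilbert seminorm, continuous uniformly for $\lambda\in\Sigma$. It is $S$-invariant by construction, and $M$-invariant since $M$ normalizes $S$ and acts on $\cA_{\gamma'}$ by signs.

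\textsc{Step II.} Let $\beta$ be a simple root and let $k_\beta\in K_\beta$ represent its reflection. Take a chamber with a wall in $\beta^\perp$, and $u\in\cA_{\gamma'}$. For $s\in S$ write $k_\beta^{-1}s=\tilde sk$, with $\tilde s\in S$ and $k\in K_\beta$. The map $s\mapsto\tilde s$ preserves $ds$, and
\[
|uf_{\pi(k_\beta)v}(s)|=|uf(\tilde sk)|=|(\Ad(k)u)f(\tilde s)| .
\]
On the boundary of the half-plane we have $k\cdot\infty=\tilde s^{-1}\cdot0=-x(\tilde s)$. So $k$ is within $C\theta(\tilde s)^{1/2}$ of $M$. Hence $\Ad(k)u=\pm u+O(\theta(\tilde s)^{1/2})$ in the finite-dimensional span of $\Ad(K_\beta)u$. This span lies in $\cA_{q_0\gamma}\cU$, because $(\gamma,\beta)=0$ implies that $G_\beta$ fixes $\cA_{q_0\gamma}$ pointwise. By Lemma~\ref{ell} and Propositions~\ref{finite} and~\ref{hardy},
\[
\|f_{\pi(k_\beta)v}\|_{\gamma'}\le\|f\|_{\gamma'}+C\|f\|_{q_0\gamma,\theta}\le C'\|f\|_{\gamma'} .
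\]
The Bruhat decomposition now gives $\mathsf N_\lambda(\pi_\lambda(g)v)\le C\,\mathsf N_\lambda(v)$ for all $g\in G$ and $\lambda\in\Sigma$.

\textsc{Step III.} If $I(\sigma,\lambda)$ is irreducible, then $\mathsf N_\lambda$ is a norm. Otherwise its kernel, which is closed and invariant, would be the whole space. By Lemma~\ref{ell}, $Df_v(1)$ would vanish for all $v$ and all $D\in\cA_{\gamma'}\cU$, so $\cA_{\gamma'}$ would annihilate the contragredient principal series. But $\cU/\cU\ker\chi_{-\lambda}$ acts faithfully on that series, as an algebra of twisted differential operators on the flag variety~\cite{BB}, whose real points are Zariski dense. By~\cite{Ko1}, it contains $E_{\gamma'}$ with multiplicity equal to the dimension of the zero weight space, which is positive as $\gamma'\in\cR$. This is a contradiction.

\textsc{Step IV.} Now take any $\lambda\in\cP+i\af$. A principal series is irreducible if its parameter is integral on no coroot~\cite{SV}. Hence, for a small $\eps>0$, the circle $\Sigma=\{\lambda+z\rho\colon|z|=\eps\}$ lies in the tube and consists of irreducible parameters. Define
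\[
\|v\|^2=\inf\int_{|z|=\eps}\mathsf N_{\lambda+z\rho}(\mathbf v(z))^2\,|dz|,
\]
where $\mathbf v$ runs through the entire functions with values in the Fr\'echet space of the principal series such that $\mathbf v(0)=v$. This is a quotient of a Hilbert seminorm, hence a Hilbert seminorm. Constant functions show that it is continuous. The functions $\pi_{\lambda+z\rho}(g)\mathbf v(z)$ show that $\|\pi_\lambda(g)v\|\le C\|v\|$.

Finally, let $P'$ be the projector on a $K$-isotypic component. It is bounded for $\mathsf N_{\lambda+z\rho}$, uniformly in $z$. On the unit sphere of its range, $\mathsf N_{\lambda+z\rho}(v)$ is positive and, by Fatou's lemma, lower semi-continuous in $(z,v)$; so it is bounded below. Cauchy's formula then gives $|P'v|\le C_{P'}\|v\|$. Thus $\|\cdot\|$ is a norm.
\end{proof}

\subsection{Parameters Outside the Tube}

\begin{theorem}\label{nec}
If $I(\sigma,\lambda)$ is uniformly bounded, then $\Re\lambda\in\overline\cP$.
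\end{theorem}

The proof rests on a contraction estimate, for which we need some notation. Let $H$ be the completion of $I(\sigma,\lambda)$ for a uniformly bounded norm. Take $\mu\in W\omega_i$, let $P=LU$ be the parabolic subgroup with Lie algebra $\qf=\lf\oplus\uf$, and let $e\in\nf\cap\lf$ be regular nilpotent in $\lf$. Put
\[
a_t=\exp(-t\mu),\qquad\vartheta=\varrho(\mu)-\kappa(\mu),\qquad d=\sum_{j>0}(\dim\g_j-d_j).
\]
For $0<h\le1$, $Z\in\g$, and $\psi\in C_c^\infty(\qf)$, define
\[
\pi_h(Z)=\ee^{-i(e,Z)/h}\pi(\exp hZ),\qquad\widetilde Z=h\,\pi(Z)-i(e,Z)/h,\qquad\pi_h(\psi)=\int_\qf\psi(Z)\pi_h(Z)\,dZ .
\]
Let $|v|_m$ be the sum of the norms of $\widetilde Z_1\cdots\widetilde Z_lv$, for $l\le m$ and for the $Z_i$ in a basis of $\g$. Up to powers of $h$, it is equivalent to the $m$-th Sobolev norm of $H$.

\begin{lemma}\label{contr}
Take $\psi\in C_c^\infty(\qf)$ and $m\ge d+1+\vartheta$. There is $C$ such that, for every $t\ge0$ and all $h\le h(t)$,
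\[
|\pi_h(\psi)\pi(a_t)v|_m\le C\ee^{-\vartheta t}|v|_m .
\]
\end{lemma}

\begin{proof}
\textsc{Step I.} We first show that, uniformly for $\psi$ in a bounded subset of $C_c^\infty(\qf)$,
\begin{equation}\label{gain}
\|\pi_h(\psi)\pi(a_t)v\|\le C\ee^{-\vartheta t}|v|_{d+1}\qquad(h\le h(t)).
\end{equation}
It suffices to prove this in an ultrapower of $H$ along an arbitrary sequence $h\to0$. Let $H_0$ be the closure, in the ultrapower, of the families $(v_h)$ with $|v_h|_1$ bounded. We have $\|\pi_h(Z)v-v\|\le C|Z||v|_1$ and
\begin{equation}\label{comm}
\widetilde Y\pi_h(Z)=\pi_h(Z)\big(\widetilde{Y'}+i(e,Y'-Y)/h\big),\qquad Y'=\ee^{-h\ad Z}Y.
\end{equation}
So the $\pi_h(Z)$ induce uniformly bounded operators $\pi_0(Z)$ on $H_0$, strongly continuous in $Z$. By the Campbell--Hausdorff formula,
\[
\pi_0(Z)\pi_0(Z')=\ee^{i(e,[Z,Z'])/2}\pi_0(Z+Z').
\]
Since $a_t$ fixes $e$, the operator $\pi(a_t)$ acts on $H_0$ and conjugates $\pi_0(Z)$ to $\pi_0(\Ad(a_t)Z)$. The $\pi_0(Z)$ generate a nilpotent, hence amenable, group. By~\cite{Dix} they are unitary for an equivalent scalar product, with constants depending only on $\sup_g\|\pi(g)\|$.

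Choose $V_l\in\g_{j_l}$ and $\bar V_l\in\g_{-j_l}$, with $j_l>0$ and $l=1,\dots,d$, such that $(e,[V_l,\bar V_{l'}])=\delta_{ll'}$. Then $\sum j_l=2\vartheta$. By the Stone--von Neumann theorem, $H_0=L^2(\R^d;H')$, where $\pi_0(\sum y_lV_l)$ is multiplication by $\ee^{iy\cdot\zeta}$ and the $\bar V_l$ generate the translations. A family with $|v_h|_{d+1}\le1$ defines a function $v(\zeta)$ with $d$ derivatives in $L^2$, so $\|v(\zeta)\|\le C$.

In the integral defining $\pi_0(\psi)\pi(a_t)v$, integrate first over the span of the $V_l$. This writes the vector as an integral, over a bounded set of $Z'$, of vectors
\[
\pi_0(Z')\pi(a_t)\big[\chi_{Z'}(\ee^{j_1t}\zeta_1,\dots,\ee^{j_dt}\zeta_d)\,v(\zeta)\big],
\]
where the $\chi_{Z'}$ are partial Fourier transforms of $\psi$, bounded in $L^2(\R^d)$. Each of these vectors has norm at most $C\ee^{-\vartheta t}$, whence~\eqref{gain}.

\textsc{Step II.} In~\eqref{comm}, split $Y'$ along $\qf\oplus\bar\uf$. For $Y''\in\qf$, the operator $\pi_h(Z)\widetilde{Y''}$ is a derivative of $\pi_h(Z)$ in $Z\in\qf$ plus a multiple of $\pi_h(Z)$. The coefficients are smooth in $(h,Z)$ up to $h=0$. Integrating by parts and iterating, we write each $\widetilde Z_1\cdots\widetilde Z_{m'}\pi_h(\psi)$, $m'\le m$, as a finite sum of operators $\pi_h(\psi')\widetilde Y_1\cdots\widetilde Y_l$. Here $l\le m$, the $Y_i$ are root vectors in $\bar\uf$, and the $\psi'$ stay in a bounded set. Moving the $\widetilde Y_i$ across $\pi(a_t)$ gains a factor at most $\ee^{-lt}$. If $l\ge\vartheta$ this is enough. Otherwise $l+d+1\le m$, and we apply~\eqref{gain}.
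\end{proof}

\begin{proof}[Proof of Theorem~\ref{nec}]
\textsc{Step I.} Fix $i$. Among the $\mu\in W\omega_i$ which minimize $(\Re\lambda,\mu)$, choose one which maximizes $(\rho,\mu)$. As $\cP=-\cP$, it suffices to prove that $(\Re\lambda,\mu)\ge-\kappa(\mu)$.

Comparing $\mu$ with its reflections, we see that $(\Re\lambda,\alpha)>0$ for every $\alpha>0$ with $(\alpha,\mu)<0$. Hence the intertwining integral
\[
Jv(l)=\int_{(U\cap N)\backslash U}v(ul)\,du\qquad(l\in L)
\]
converges absolutely~\cite[Chapter VII]{Kn}. It is a continuous map to a principal series $\varsigma$ of $L$, with
\[
J\pi(lu)=\varsigma(l)J,\qquad\varsigma(a_t)=\ee^{-t((\lambda,\mu)+\varrho(\mu))}.
\]
Moreover, $J$ has a continuous linear right inverse $J'$. Indeed, $J$ restricts to the submanifold $B\backslash BP$ and integrates along the fibres of its projection to the compact manifold $(B\cap L)\backslash L$. One obtains $J'$ by multiplying by a compactly supported fibre density of integral one and extending to $B\backslash G$.

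\textsc{Step II.} Take $\psi\ge0$ even, with integral one and support in a ball of radius $\eps$. Define $\varsigma_h$ as $\pi_h$, letting $U$ act trivially, and consider $R_h=\varsigma_h(\psi)$ on $L^2(K\cap L)$. Let $R_h^0$ be the same operator for the unitary principal series of $L$ whose parameter has the same imaginary part. Then $R^0_h$ is self-adjoint and $\|R_h-R_h^0\|\le Ch$.

In the non-compact picture of this unitary representation, consider the unit vectors
\[
w_h(\exp Y)=c_h\ee^{i(e,Y)/h^2}\chi(Y/h),\qquad Y\in\bar\nf\cap\lf,
\]
for a fixed non-zero $\chi\in C_c^\infty$. An element $Z\in\lf$ acts by a smooth first order operator, whose vector field at $Y=0$ is the $\bar\nf$-component of $Z$. As $e$ is orthogonal to $\sk$, it follows that $\|\widetilde Zw_h\|\le C|Z|$. Thus $\|R_h^0w_h-w_h\|\le C\eps$, and $\|R_h^0\|\ge1/2$ if $\eps$ is small. With $n=\lfloor h^{-1/2}\rfloor$, we deduce for small $h$ that
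\[
\|R_h^{n+1}\|\ge2\|R_h^0\|^{n+1}-(\|R_h^0\|+Ch)^{n+1}\ge2^{-n-2}.
\]

\textsc{Step III.} By the Casselman--Wallach theorem, there are $m\ge d+1+\vartheta$ and $c>0$ such that, for small $h$,
\[
\|Jv\|_{L^2}\le h^{-c}|v|_m,\qquad|J'R_hw|_m\le h^{-c}\|w\|_{L^2}.
\]
For the second bound we also use that $R_h$ is smoothing, with bounds polynomial in $1/h$. Fix $t>0$. Since
\[
J\big(\pi_h(\psi)\pi(a_t)\big)^nJ'R_h=\varsigma(a_t)^nR_h^{n+1},
\]
Lemma~\ref{contr} gives $2^{-n-2}|\varsigma(a_t)|^n\le h^{-2c}(C\ee^{-\vartheta t})^n$. Taking $n$-th roots and letting $h\to0$, we get $|\varsigma(a_t)|\le2C\ee^{-\vartheta t}$, with $C$ independent of $t$. Letting $t\to\infty$, we conclude that $(\Re\lambda,\mu)+\varrho(\mu)\ge\vartheta=\varrho(\mu)-\kappa(\mu)$.
\end{proof}

\end{document}
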